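\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\htwo}{H^{2|2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\begin{center}
{\LARGE An exact critical exponent for the edge-reinforced random walk and the $\htwo$ model with random hierarchical interactions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the linearly edge-reinforced random walk on the hierarchical lattice with initial weights $a\|x-y\|^{-1-\sigma}$, $0<\sigma<1$. Equivalently, we study the $\htwo$ model with independent Gamma distributed interactions having these means. We prove that at the critical point between recurrence and transience, the susceptibility of a block of volume $L$ equals $L^\sigma$ up to powers of $\log L$. This determines the anomalous dimension $\eta=2-\sigma$ of the localization transition. For every value of $a$, the growth exponent of the susceptibility exists and is $0$, $\sigma$, or $1$. We also prove the critical upper bound on $\Z^d$, for weights $a\|x-y\|^{-d-\sigma}$ with $0<\sigma<d$.\footnote{MSC2020 subject classifications: Primary 82B27; Secondary 60K35, 82B20.}
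\end{abstract}

\section{Introduction and results}

Zirnbauer \cite{Z} proposed the non-linear supersymmetric hyperbolic sigma model, or $\htwo$ model, as a tractable model of the Anderson transition. On $\Z^d$ with $d\ge3$ it has a localized phase \cite{DS} and an ordered phase \cite{DSZ}. On $\Z^2$, Wang and Zeng \cite{WZ} recently proved exponential localization for all constant weights.

Sabot and Tarr\`es \cite{ST} identified the horospherical field of the model with the random environment of the vertex-reinforced jump process. They also showed that independent Gamma distributed weights turn it into the environment of the linearly edge-reinforced random walk. This walk has both phases for $d\ge 3$ as well \cite{ST,ACK,DST}. By the monotonicity theorem of Poudevigne \cite{P}, a single critical value separates recurrence from transience.

Much less is known about the transition itself. On regular trees it is of infinite order \cite{PW}. In finite dimensions, the critical field is expected to be multifractal, with non-trivial power laws for its moments. To our knowledge, no exponent of this transition has been determined in the literature for a lattice of finite dimension.

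Our starting point is the work \cite{DMR} of Disertori, Merkl, and Rolles; see also \cite{DMR2}. They prove that the Lorentz symmetry is broken on the hierarchical lattice for deterministic weights of size at least $8\overline W4^{-r}r^\alpha$ at hierarchical distance $r$, where $\alpha>3$ and $\overline W$ is large. We take Gamma distributed weights on the same lattice and pass from the ordered phase to the critical point.

\subsection{The model and the reinforced walk}

Let $V$ be a finite set with weights $W_{ij}=W_{ji}\ge0$ on its pairs. The field $u$ of the $\htwo$ model pinned at $x\in V$ has $u_x=0$ and the law
\begin{align}\label{eq:mu}
e^{-\sum_{\{i,j\}}W_{ij}(\cosh(u_i-u_j)-1)}
\Big(\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}W_{ij}e^{u_i+u_j}\Big)^{1/2}
\prod_{i\ne x}\frac{e^{-u_i}\,du_i}{\sqrt{2\pi}},
\end{align}
where $\mathcal T$ runs over the spanning trees. If the positive weights do not connect $V$, we use \eqref{eq:mu} on the component of $x$ and set $e^{u_i}=0$ elsewhere.

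Given parameters $a_{ij}=a_{ji}\ge0$, let the weights be independent, with $W_{ij}$ Gamma distributed with shape $a_{ij}$ and rate $1$. Shape $0$ means $W_{ij}=0$. Averaging over the weights and the field, we define
\begin{align}
\tau_V(x,y):=\E[e^{u_y/2}]\quad(u\text{ pinned at }x),\qquad
S(V):=\sum_{x,y\in V}\tau_V(x,y).
\end{align}
The two-point function $\tau_V$ is symmetric and takes values in $[0,1]$. On a connected graph one has $\E[e^{u_y}]=1$ whatever the weights, so localization is detected by fractional moments such as this one.

The edge-reinforced random walk jumps from $i$ to $j$ with probability proportional to $a_{ij}$ plus the number of its earlier crossings of $\{i,j\}$. By \cite[Theorems 1 and 2]{ST}, the walk started at $x$ is the mixture of the reversible Markov chains with conductances $W_{ij}e^{u_i+u_j}$.

\paragraph{Aim of this paper.}
We find the growth rate of $S$ at the critical point. The main tool is Theorem~\ref{thm:general}, which is valid on every finite graph. It says that the threshold at which additional weak interactions between all pairs of vertices become relevant is $1/S$, up to logarithmic factors.

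\subsection{Hierarchical and Euclidean models}

We consider two lattices.
\begin{itemize}
\item The \emph{hierarchical lattice} is the group of binary sequences $(x_0,x_1,\ldots)$ with finitely many ones. Here $\Lambda_k$ is the subgroup of sequences with $x_l=0$ for all $l\ge k$. We set $\|x\|=\min\{2^k:x\in\Lambda_k\}$ for $x\neq0$, and $d=1$.
\item On $\Z^d$, we use the maximum norm and $\Lambda_k=\{0,\ldots,2^k-1\}^d$.
\end{itemize}
In both cases $|\Lambda_k|=2^{dk}$, and $\Lambda_{k+K}$ is tiled by $2^{dK}$ translates of $\Lambda_k$, called $k$-blocks. For $0<\sigma<d$ and $a>0$ we set
\begin{align}
a_{xy}=a\|x-y\|^{-d-\sigma},\qquad
\chi_k=\chi_k(a):=\frac{S(\Lambda_k)}{|\Lambda_k|}.
\end{align}
Thus $\chi_k\in[1,2^{dk}]$ is the susceptibility of a block with free boundary conditions. The reinforced walk on the infinite lattice is called recurrent if it returns to its starting point almost surely, and transient otherwise. Recurrence is monotone in $a$, see Lemma~\ref{le:criterion}. We denote the critical value by $a_c$.

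\begin{theorem}[Critical exponent of the hierarchical model]\label{thm:hier}
Consider the hierarchical lattice with $0<\sigma<1$. There are $0<a_-\le a_c\le a_+<\infty$ and $D<\infty$ such that the following hold for all $k\ge2$.
\begin{enumerate}
\item For $a\in[a_-,a_+]$, and in particular for $a=a_c$,
\begin{align}\label{eq:main}
k^{-D}\,2^{\sigma k}\le\chi_k\le k^{D}\,2^{\sigma k}.
\end{align}
\item For $a<a_-$, the walk is recurrent and $\chi_k\le e^{C(\log k)^2}$.
\item For $a>a_+$, the walk is transient and $\chi_k\ge 2^ke^{-C(\log k)^2}$.
\end{enumerate}
The constant $C$ depends on $a$ and $\sigma$.
\end{theorem}

With the usual convention $\chi\approx L^{2-\eta}$ for a block of diameter $L=2^k$, the bounds \eqref{eq:main} say that $\eta=2-\sigma$.

The result can be restated for the observable of \cite{DMR}. The model has a second real field $s$. Given $u$, it is the Gaussian free field with conductances $W_{ij}e^{u_i+u_j}$ and $s_x=0$. The hyperbolic cosine of the distance between the spins at $x$ and $y$ is $B_{xy}=\cosh u_y+\frac12s_y^2e^{u_y}$.

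\begin{corollary}\label{cor:B}
On the hierarchical lattice at $a=a_c$, there is $D'<\infty$ such that for all $k\ge2$ the model on $\Lambda_k$ satisfies
\begin{align}
k^{-D'}2^{-(1-\sigma)k}\le\frac1{|\Lambda_k|^2}\sum_{x,y\in\Lambda_k}\E[B_{xy}^{-1/2}]\le k^{D'}2^{-(1-\sigma)k}.
\end{align}
\end{corollary}

On the Euclidean lattice we obtain the upper bound.

\begin{theorem}[Infrared bound on $\Z^d$]\label{thm:Zd}
Consider $\Z^d$ with $d\ge1$ and $0<\sigma<d$. There are $0<a_c\le a_+<\infty$ and $D<\infty$ such that $\chi_k\le k^D2^{\sigma k}$ for all $a\le a_+$ and $k\ge2$. For $a>a_+$, the walk is transient and $\chi_k\ge2^{dk}e^{-C(\log k)^2}$.
\end{theorem}

\subsection{General finite graphs}

Both theorems follow by iterating the next result.

\begin{theorem}[Stability and gluing]\label{thm:general}
There is an absolute constant $\ell_0$ with the following property. Let $\ell\ge\ell_0$ and $|V|\le e^{\ell/2}$, and let $a_{xy}\ge0$ be arbitrary parameters on $V$.
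\begin{enumerate}
\item[(a)] If $a_{xy}\le a'_{xy}\le a_{xy}+\ell^{-8}/S(V)$ for all $x\ne y$, then the model with parameters $a'$ satisfies $S'(V)\le\ell^7S(V)$.
\item[(b)] Let $V$ be the disjoint union of $A_1,\ldots,A_n$, where $n\ge4\ell$. Assume that
\begin{align}
0<\ell^{12}|A_i|\le S_0\le S(A_i)\quad\text{for all }i,
\end{align}
and that $a_{xy}\ge\ell^{12}/S_0$ whenever $x$ and $y$ lie in different sets $A_i$. Then $S(V)\ge\ell^{-18}n^2S_0$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

The formula $\eta=2-\sigma$ is the classical prediction for long-range spin systems \cite{FMN}. The closest rigorous results are those of Hutchcroft for Bernoulli percolation: two-sided bounds on the hierarchical lattice \cite{H1}, and upper bounds on $\Z^d$ \cite{H2}. We borrow his overall strategy, which is to show that a quantity that is too large at one scale runs away under renormalization.

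His proofs use clusters, the BK inequality, and the fact that adding edges leaves the existing configuration unchanged. These tools are not available here, since a new edge changes the law of the whole field. We replace them by three ingredients.
\begin{itemize}
\item We probe the model with a random pinning whose tail exponent is $1/2$. It plays the role of the ghost field in percolation \cite{AB}.
\item The joint law of the weights, the pinning, and the field turns out to be log-concave in the logarithms of Gaussian elimination pivots. The Brascamp--Lieb inequality then gives a variance bound with an absolute constant. The pivots themselves were used in \cite{STZ} to compute a normalization.
\item The response of a mean effective weight to one additional edge can be computed by a reduction to two vertices. The reduction and the mean effective weight come from \cite{P}. A different lower bound on the derivative of this mean is the main ingredient of \cite{WZ}.
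\end{itemize}

Some questions remain open. We expect that $a_-=a_+$, but we do not prove it. Theorem~\ref{thm:hier} shows only that the exponent would be the same throughout any intermediate phase. We do not prove the lower bound in \eqref{eq:main} on $\Z^d$. Our method uses the sparsity of the Gamma weights on long edges, and it does not give the exponents of the nearest-neighbor model.

\paragraph{How this paper is organized.}
Section~\ref{sec:general} treats finite graphs and ends with the proof of Theorem~\ref{thm:general}. Section~\ref{sec:lattice} carries out the renormalization and relates it to the reinforced walk. The letters $c$ and $C$ denote positive constants whose values may change. In Section~\ref{sec:general} they are absolute.

\section{Bounds on general graphs}\label{sec:general}

\subsection{Notation and known results}

Fix weights $W$ on $V$ with zero diagonal, and a pinning $\eta\in[0,\infty)^V$. (From now on, $\eta$ always denotes a pinning.) For $\beta\in\mathbb R^V$ set $H=\diag(\beta)-W$, $G=H^{-1}$, and $\psi=G\eta$. The measure
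\begin{align}\label{eq:nu}
\nu^{W,\eta}(d\beta)=1_{\{H>0\}}
\frac{\exp\big(-\frac12\langle1,H1\rangle-\frac12\langle\eta,G\eta\rangle+\langle\eta,1\rangle\big)}
{(2\pi)^{|V|/2}\sqrt{\det H}}\,d\beta
\end{align}
is a probability measure, and the entries of $G$ are non-negative \cite{STZ,LW,SZ}.

Let $Z$ denote a standard normal variable. For $g>0$, let $I_g$ denote the inverse Gaussian variable whose logarithm has density $\sqrt{g/2\pi}\,e^{-u/2-g(\cosh u-1)}$. Set $I_0=0$. We use three known results.

\begin{enumerate}
\item[(P1)] \emph{Elimination} \cite[Lemma 5]{SZ}. Let $V$ be the disjoint union of $U$ and $R$. Then $\beta_U$ has law $\nu^{W_{UU},\,\eta_U+W_{UR}1}$. Given $\beta_U$, the pair $(G_{RR},\psi_R)$ is distributed as $(G,\psi)$ in the model on $R$ with weights and pinning
\begin{align}
\check W_{xy}=W_{xy}+W_{xU}H_{UU}^{-1}W_{Uy}\quad(x\neq y),\qquad
\check\eta=\eta_R+W_{RU}H_{UU}^{-1}\eta_U.
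\end{align}
For a single vertex with pinning $s$,
\begin{align}\label{eq:laplace}
\E[e^{-\lambda\beta/2}]=(1+\lambda)^{-1/2}e^{-s(\sqrt{1+\lambda}-1)}.
\end{align}
In particular $\beta$ stochastically dominates $Z^2$. Moreover, $\psi=s/\beta$ has the law of $I_s$.

\item[(P2)] \emph{The field} \cite[Theorem C]{SZ}. If $\eta=0$, then $e^{u_y}=G_{xy}/G_{xx}$ defines the field pinned at $x$. The variable $1/G_{xx}$ is independent of this field and has the law of $Z^2$. For general $\eta$, add a vertex $\rho$ with weights $W_{y\rho}=\eta_y$. Then $\psi$ has the law of $e^u$, where $u$ is pinned at $\rho$.

\item[(P3)] \emph{Monotonicity} \cite[Theorem 6]{P}, see also \cite[Theorem 2.11]{PW}. For deterministic weights and convex $f$, the expectation of $f(e^{u_y})$ is non-increasing in every weight.
\end{enumerate}

By (P3), $\tau_V$ increases when we add vertices or increase parameters. Differentiating the normalization of \eqref{eq:nu} at a strictly positive $\eta$ gives
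\begin{align}\label{eq:moments}
\E[\psi_x]=1,\qquad\E[\psi_x\psi_y]=1+\E[G_{xy}].
\end{align}

For $\eta=0$, let $g_{xy}$ be the \emph{effective weight}, that is, $\check W_{xy}$ for $R=\{x,y\}$. We set $g_{xx}=\infty$. Given $g_{xy}=g$, the variable $e^{u_y}$, with $u$ pinned at $x$, has the law of $I_g$. Hence $\tau_V(x,y)=\E[\kappa(g_{xy})]$, where $\kappa(g):=\E[\sqrt{I_g}]$. The explicit density gives
\begin{align}\label{eq:kappa}
c\,(\sqrt g\wedge1)\le\PP(I_g\ge1)\le\kappa(g)\le1\wedge C\sqrt g\log(e+1/g).
\end{align}
Since $He^u$ vanishes off $x$, the matrix $\diag(e^u)H\diag(e^u)$ agrees, apart from its $(x,x)$ entry, with the Laplacian of the conductances $W_{ij}e^{u_i+u_j}$. Therefore this network is electrically equivalent, on any set $R\ni x$, to the network with conductances $\check W_{ij}e^{u_i+u_j}$.

Finally, there is a coupling in which
\begin{align}\label{eq:free}
G_{xy}\le G^0_{xy}\quad\text{for all }x,y,
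\end{align}
where $G$ comes from $\nu^{W,\eta}$ and $G^0$ from $\nu^{W,0}$. To construct it, attach to each $x$ a new leaf with weight $\eta_x$, and take the model without pinning on the enlarged graph. By (P1), its marginal on $V$ is $\nu^{W,\eta}$. Eliminating the leaves gives the model $\nu^{W,0}$. This operation only lowers the diagonal of $H_{VV}$, so it increases the entries of the inverse.

\subsection{An illustrative example}

The following heuristic is not used in the proofs. Consider a star with $n$ leaves and all weights equal to $\alpha$, where $1/n\ll\alpha\ll1$. Up to logarithms, $\tau\approx\alpha$ between two leaves, so $S\approx n^2\alpha$.

Join this star to a second one, with weights $\alpha'$, by $N$ unit edges between leaves. The mean effective weight between the two centers is of order $N(\alpha\wedge\alpha')$. If $\alpha=\alpha'$, the stars merge when $N/n^2\approx1/S$, as in Theorem~\ref{thm:general}. If $\alpha'\ll\alpha$, the weaker scale limits the connection. A general graph mixes many scales, so we must find two sets $A_i$ that work at the same scale. This is why part (b) asks for about $\ell$ sets.

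Pinning a leaf with strength $\eta$ pins the center with mean strength of order $\eta\wedge\alpha$. If $\PP(\eta>t)\approx\eps/\sqrt t$, the average of this quantity is of order $\eps\sqrt\alpha$ for every $\alpha\in[\eps^2,1]$. Such a pinning therefore measures square roots of effective weights, at all scales at once.

\subsection{Random pinning and a variance bound}

For the rest of Section~\ref{sec:general}, let $\ell\ge\ell_0$, $|V|\le e^{\ell}$, and $e^{-\ell}\le\eps\le1/2$. The weights are Gamma distributed as above. Independently of them, let the $\eta_x$ be i.i.d., with density proportional to $t^{-3/2}e^{-t}$ on $(\eps^2/2,1)$. Given $(W,\eta)$, let $\beta$ have law $\nu^{W,\eta}$. The symbols $\tau_V$ and $S$ still refer to the model without pinning.

For $\delta\in[\eps^2,1]$ we have
\begin{align}\label{eq:eta}
\frac{c\eps}{\sqrt\delta}\le\PP(\delta/2<\eta_x\le\delta)\le\frac{C\eps}{\sqrt\delta},
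\qquad\E[\sqrt{\eta_x}]\le C\ell\eps,
\end{align}
and the upper bound on the probability holds for all $\delta>0$. The \emph{scale} of $\eta_x$ is the number $\delta\in\{1,\frac12,\frac14,\ldots\}$ with $\delta/2<\eta_x\le\delta$. There are at most $3\ell$ scales.

For $x\ne y$, $A\subseteq V$, and a set $\cP$ of ordered pairs of distinct vertices, define
\begin{align}
T_{xy}=\eta_xG_{xy}\eta_y,\quad T_x=\sum_{y\ne x}T_{xy},\quad
T_A=\sum_{x\in A}T_x,\quad T_\cP=\sum_{(x,y)\in\cP}T_{xy}.
\end{align}
All of these are at most $\sum_x\psi_x$, and hence have finite moments.

\begin{lemma}[Variance bound]\label{le:var}
For every $\cP$, one has $\Var(T_\cP)\le2\,\E[T_\cP]$.
\end{lemma}

\begin{proof}
The exponent in \eqref{eq:nu} contains the terms $\sum_eW_e+\sum_x\eta_x$. They cancel the exponential factors in the densities of $W$ and $\eta$. The joint density of $(W,\eta,\beta)$ is therefore proportional to
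\begin{align}
\prod_{e:\,a_e>0}W_e^{a_e-1}\prod_x\eta_x^{-3/2}\cdot
\frac{1_{\{H>0\}}}{\sqrt{\det H}}\exp\Big(-\frac12\sum_x\beta_x-\frac12\langle\eta,G\eta\rangle\Big).
\end{align}
Number the vertices. Let $G^{v}$ be the inverse of the leading $v\times v$ block of $H$, and let $w_v=(W_{iv})_{i<v}$. The pivots $p_v$ are defined by
\begin{align}
\beta_v=p_v+\langle w_v,G^{v-1}w_v\rangle .
\end{align}
The map $\beta\mapsto p$ is a triangular bijection from $\{H>0\}$ onto $(0,\infty)^V$ with Jacobian $1$, and $\det H=\prod_vp_v$. Block inversion gives
\begin{align}
G^v=\begin{pmatrix}G^{v-1}&0\\0&0\end{pmatrix}+\frac1{p_v}f_vf_v^t,
\qquad f_v=\begin{pmatrix}G^{v-1}w_v\\1\end{pmatrix}.
\end{align}
By induction, the entries of $G^v$ are polynomials with non-negative coefficients in the $W_e$ and the $1/p_i$.

Now use the coordinates $z=(\log W,\log\eta,\log p)$, which range over a convex set. Each $\beta_v$ and each $\eta_xG_{xy}\eta_y$ is a sum of exponentials of linear functions of $z$. Such a sum $f$ satisfies $f\,\nabla^2f\ge\nabla f\,\nabla f^t$, by the Cauchy--Schwarz inequality. The density of $z$ is $e^{-\mathcal U}$, where
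\begin{align}
\mathcal U=\frac12\sum_x\beta_x+\frac12\langle\eta,G\eta\rangle+\text{an affine function of }z.
\end{align}
The Hessian of $\mathcal U$ is positive definite, because the terms $p_v$, $\eta_v^2/p_v$, and $W_{iv}^2/p_i$ for $i<v$ all occur. Moreover, $\mathcal U-T_\cP/2$ is convex. Unless $T_\cP$ vanishes identically, it is positive, and
\begin{align}
\nabla^2\mathcal U\ge\frac{\nabla T_\cP\,\nabla T_\cP^t}{2T_\cP}.
\end{align}
The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} now yields
\begin{align*}
\Var(T_\cP)\le\E\big[\langle\nabla T_\cP,(\nabla^2\mathcal U)^{-1}\nabla T_\cP\rangle\big]\le2\,\E[T_\cP].
\end{align*}
\end{proof}

\begin{lemma}[From the pinned model to the two-point function]\label{le:union}
If $\E[T_\cP]\ge1$, then $\eps^2\sum_{(x,y)\in\cP}\tau_V(x,y)\ge c\,\ell^{-3}$.
\end{lemma}

\begin{proof}
Lemma~\ref{le:var} and the Paley--Zygmund inequality give $\PP(T_\cP\ge\frac12)\ge\frac1{12}$. By \eqref{eq:free} and (P2), we have $T_{xy}\le\eta_x\eta_ye^{u_y}/Z^2$, where $u$ is pinned at $x$ and $\eta,u,Z$ are independent. We split according to whether $|Z|\le e^{-3\ell}$ and use \eqref{eq:eta}. This gives
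\begin{align}
c\le\E\big[\sqrt{T_\cP}\wedge1\big]\le\sum_{\cP}\E\big[\sqrt{T_{xy}}\wedge1\big]
\le\sum_\cP\big(e^{-3\ell}+C\ell^3\eps^2\tau_V(x,y)\big).
\end{align}
The terms $e^{-3\ell}$ add up to at most $e^{-\ell}$, and the claim follows.
\end{proof}

\subsection{Reduction to two vertices}

\begin{lemma}[The two-vertex model]\label{le:two}
Consider the model on $\{x,y\}$ with a fixed weight $w\ge0$ and fixed pinning $(s_x,s_y)\in(0,\infty)^2$. Set $m=s_x\wedge s_y$, $\gamma=\E[G_{xy}]$, and $\Phi(w)=s_xs_y\gamma$.
\begin{enumerate}
\item[(i)] $\Phi$ is increasing and concave, $\Phi(w)\le w\wedge m$, and $\E[\det G]\le1/(s_xs_y)$.
\item[(ii)] $\gamma\ge c/(1+s_x+s_y+s_xs_y/w)$.
\item[(iii)] There is $c_0>0$ such that $w\le c_0m$ implies $\Phi(w+1)-\Phi(w)\ge c\,(m\wedge1)$.
\item[(iv)] $\E[\psi_xG_{xy}]\ge\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\beta_y$, the vertex $x$ has pinning $s_x+ws_y/\beta_y$, and
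\begin{align}
G_{xy}=\frac{w}{s_x\beta_y+ws_y}\,\psi_x,\qquad\E[\psi_x^2\mid\beta_y]\ge\E[\psi_x\mid\beta_y]=1.
\end{align}
This proves (iv). It also gives
$\gamma=\frac w{2s_x}\int_0^\infty\E[e^{-\lambda(\beta_y+ws_y/s_x)/2}]\,d\lambda$.
We insert \eqref{eq:laplace} with $s=s_y+w$ and substitute $\sqrt{1+\lambda}=1+t/s_y$. The result is
\begin{align}\label{eq:Phi}
\Phi(w)=w\int_0^\infty e^{-t-w\omega(t)}\,dt,\qquad
\omega(t)=\frac t{s_x}+\frac t{s_y}+\frac{t^2}{2s_xs_y}.
\end{align}
In particular $\Phi(w)\le w$. Since $\det G=G_{xy}/w$, this gives the bound on $\E[\det G]$. For $w=0$ that bound is an equality, by independence.

The function $f(t)=e^{-t}/\omega'(t)$ is decreasing, with $f(0)\le m$. Integration by parts turns \eqref{eq:Phi} into
$\Phi(w)=\int_0^\infty(1-e^{-w\omega(t)})|f'(t)|\,dt$. This proves the rest of (i).

Restricting \eqref{eq:Phi} to $t\le\big(1+w/s_x+w/s_y+\sqrt{w/(s_xs_y)}\big)^{-1}$, we get
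\begin{align}
\gamma\ge e^{-2}\Big(\frac{s_xs_y}w+s_x+s_y+\sqrt{\frac{s_xs_y}w}\Big)^{-1}.
\end{align}
This implies (ii), and also $\Phi(1+m)\ge2c_0m$ for a suitable $c_0>0$. If $w\le c_0m$, concavity gives
\begin{align*}
\Phi(w+1)-\Phi(w)\ge\frac{\Phi(w+1+m)-\Phi(w)}{1+m}\ge\frac{c_0m}{1+m}.
\end{align*}
\end{proof}

We return to the graph $V$. Fix $x\ne y$, let $U=V\setminus\{x,y\}$, and let $\F$ be the $\sigma$-field generated by $W$, $\eta_U$, and $\beta_U$. By (P1), the conditional law of $\beta_U$ given $(W,\eta)$ does not involve $\eta_x$, $\eta_y$, or $W_{xy}$. In particular, $\eta_x$, $\eta_y$, and $\F$ are independent. Define
\begin{align}
w=\check W_{xy},\qquad\alpha_x(z)=(W_{xU}H_{UU}^{-1})_z\,\eta_z\quad(z\in U),\qquad\alpha_x=\sum_{z\in U}\alpha_x(z),\\
s_x=\alpha_x+\eta_x,\qquad r_x=\frac{\alpha_x\eta_x}{s_x},\qquad b_x=(\alpha_x\vee\eps^2)\wedge1,
\end{align}
and likewise for $y$. These quantities depend on the pair $\{x,y\}$, although the notation does not show it. Write $\E_*$ for the expectation given $\F$ and $\eta$. Under $\E_*$, we are in the setting of Lemma~\ref{le:two}.

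By block inversion, $G_{xz}\eta_z=G_{xx}\alpha_x(z)+G_{xy}\alpha_y(z)$ for $z\in U$. Since $\psi_x=G_{xx}s_x+G_{xy}s_y$, it follows that
\begin{align}\label{eq:Tx}
T_x=\eta_x(G_{xx}\alpha_x+G_{xy}s_y)\ge r_x\psi_x.
\end{align}

The next lemma is a converse to Lemma~\ref{le:union}.

\begin{lemma}[From the two-point function to the pinned model]\label{le:converse}
If $A\subseteq V$ and $\eps^2|A|\le1$, then
\begin{align}
\eps^2\sum_{x,y\in A,\ x\ne y}\E\big[\sqrt{b_xb_y}\big]&\le C(1+\E[T_A])^2,\label{eq:bb}\\
\eps^2\sum_{x,y\in A}\tau_V(x,y)&\le C\ell^2(1+\E[T_A])^2.\label{eq:converse}
\end{align}
\end{lemma}

\begin{proof}
If $\alpha_x\ge\eps^2$ and $b_x/2<\eta_x\le b_x$, then $r_x\ge b_x/4$. Hence \eqref{eq:eta} gives $\E[r_x+\eps^2\mid\F]\ge c\eps\sqrt{b_x}$. This bound is trivial when $\alpha_x<\eps^2$. By \eqref{eq:Tx} and \eqref{eq:moments},
\begin{align}\label{eq:product}
\E[(T_x+\eps^2)(T_y+\eps^2)\mid\F]\ge\E[(r_x+\eps^2)(r_y+\eps^2)\mid\F]\ge c\eps^2\sqrt{b_xb_y}.
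\end{align}
We sum over $x\ne y$ in $A$ and apply Lemma~\ref{le:var} to $T_A$. This proves \eqref{eq:bb}.

Next, set $\bar w=w\wedge1$. We claim that
\begin{align}\label{eq:direct}
\E[T_{xy}+T_xT_y\mid\F]\ge c\eps^2\sqrt{\bar w}\qquad\text{on }\{\bar w>b_xb_y\}.
\end{align}
By symmetry we may assume $\alpha_x\ge\alpha_y$. Then $b_y<1$, so $\alpha_y\le b_y$. From $T_y\ge\eta_yG_{xy}s_x$, \eqref{eq:Tx}, and Lemma~\ref{le:two}(iv), we get
\begin{align}\label{eq:direct2}
\E_*[T_{xy}+T_xT_y]\ge\eta_x\eta_y(1+\alpha_x)\gamma.
\end{align}
Choose $\F$-measurable $\delta_x\in[b_x,1]$ and $\delta_y\in[b_y,1]$ with $\delta_x\delta_y=\bar w$. Given $\F$, the event $\{\delta_x/2<\eta_x\le\delta_x,\ \delta_y/2<\eta_y\le\delta_y\}$ has probability at least $c\eps^2/\sqrt{\bar w}$. On this event, $s_y\le2\delta_y$ and $s_x\le2(1+\alpha_x)\delta_x$. Lemma~\ref{le:two}(ii) then gives $\gamma\ge c/(1+\alpha_x)$, so the right side of \eqref{eq:direct2} is at least $c\bar w$. This proves \eqref{eq:direct}.

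It remains to bound $\tau_V(x,y)$. Add a vertex $\rho$, joined to each $z\in U$ with weight $\eta_z$ and not joined to $x$ or $y$. By (P3), this increases the two-point function. In the model without pinning on the enlarged graph, $\beta_U$ has the same law as before. Eliminating $U$ leaves a triangle with weights $w,\alpha_x,\alpha_y$. Eliminating $\rho$ as well leaves the effective weight
\begin{align}
g=w+\frac{\alpha_x\alpha_y}{\alpha_x+\alpha_y}\,I_{\alpha_x+\alpha_y},
\end{align}
where the last term is $0$ if $\alpha_x\alpha_y=0$. By \eqref{eq:kappa}, we have $\kappa(t)\le C\ell\,(\sqrt t\wedge1+\eps^2)$ for all $t\ge0$. We apply this twice. If, say, $\alpha_x\ge\alpha_y$, then
\begin{align}
\E[\kappa(g)\mid\F]\le C\ell\Big(\sqrt{\bar w}+\eps^2+1\wedge\sqrt{\alpha_y}\,\kappa(\alpha_x+\alpha_y)\Big)
\le C\ell^2\big(\sqrt{\bar w}+\sqrt{b_xb_y}\big).
\end{align}
Together with \eqref{eq:product} and \eqref{eq:direct}, this gives
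\begin{align}
\eps^2\tau_V(x,y)\le C\ell^2\,\E\big[T_{xy}+(T_x+\eps^2)(T_y+\eps^2)\big].
\end{align}
We sum and use Lemma~\ref{le:var} again. The diagonal terms in \eqref{eq:converse} contribute $\eps^2|A|\le1$.
\end{proof}

\subsection{The response to an additional edge}

Let $(A_i)$ be a partition of $V$. For $x\in A_i$, let $T_x'=\sum_{z\notin A_i}T_{xz}$, and set $F=\sum_xT_x'$. Thus $F=T_\cP$, where $\cP$ consists of the pairs in different classes. For the partition into singletons, $F=T_V$. We write $\partial_{xy}$ for the derivative with respect to $a_{xy}$, taken from the right at $0$.

\begin{lemma}[Bounds on the derivative]\label{le:response}
For all $x\ne y$,
\begin{align}\label{eq:resp-up}
0\le\partial_{xy}\E[F]\le C\ell^3\,\E\big[\sqrt{b_xb_y}\big].
\end{align}
If $x$ and $y$ lie in different classes, and $E_{xy}$ is the event that $\eta_x$ and $\eta_y$ have the same scale, then
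\begin{align}\label{eq:resp-low}
\E[T_xT_y1_{E_{xy}}]\le C\ell\eps^2\,\partial_{xy}\E[F]+C\,\E[T_{xy}+T_x'T_y+T_xT_y'].
\end{align}
\end{lemma}

\begin{proof}
\emph{An exact formula.} Let $s_x^i=\sum_{z\in A_i\cap U}\alpha_x(z)+\eta_x1_{\{x\in A_i\}}$ and $h_x^i=s_x^i/s_x$, and likewise for $y$. Both $(h_x^i)_i$ and $(h_y^i)_i$ are probability vectors. Let $\check G$ be the restriction of $G$ to $\{x,y\}$.

By block inversion, $F$ equals $\sum_i\langle s^i,\check G(s-s^i)\rangle$ plus a function of $(H_{UU},\eta_U)$. Since $\E_*[\psi_x]=1$, we have $\E_*[G_{xx}]=(1-s_y\gamma)/s_x$, and similarly for $y$. Expanding, we obtain
\begin{align}
\E_*[F]=\Delta\,\Phi(w)+\text{terms not involving }W_{xy},\qquad
\Delta:=\sum_i(h_x^i-h_y^i)^2\le2.
\end{align}
Thus $\E[F\mid W]$ is a bounded Lipschitz function of $W$. As a function of its shape parameter, a Gamma variable is a subordinator with L\'evy measure $t^{-1}e^{-t}dt$. It follows that $\E[F]$ is continuously differentiable in the parameters, and
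\begin{align}\label{eq:russo}
\partial_{xy}\E[F]=\E\Big[\Delta\int_0^\infty\big(\Phi(w+t)-\Phi(w)\big)\frac{e^{-t}}t\,dt\Big].
\end{align}

\emph{Proof of \eqref{eq:resp-up}.} By Lemma~\ref{le:two}(i), we have $0\le\Phi(w+t)-\Phi(w)\le t\wedge m$, where $m=s_x\wedge s_y\ge\eps^2/2$. The integral in \eqref{eq:russo} is therefore at most
\begin{align*}
C\ell\,(m\wedge1)\le C\ell\,(\sqrt{b_x}+\sqrt{\eta_x})(\sqrt{b_y}+\sqrt{\eta_y}).
\end{align*}
We integrate over $\eta_x$ and $\eta_y$, using \eqref{eq:eta} and $\eps^2\le b_x\wedge b_y$.

\emph{Proof of \eqref{eq:resp-low}.} Let $x\in A_i$ and $y\in A_j$. For $v\in\{x,y\}$ set
\begin{align*}
P_v=\sum_{z\in A_i\cap U}\alpha_v(z),\qquad M_v=\sum_{z\in A_j\cap U}\alpha_v(z).
\end{align*}
Then
\begin{align}
T_x-T_x'=\eta_x(\check GP)_x,\quad T_y-T_y'=\eta_y(\check GM)_y,\quad
T_x'\ge\eta_x(\check GM)_x,\quad T_y'\ge\eta_y(\check GP)_y.
\end{align}
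We have the identity
$(\check GP)_x(\check GM)_y-(\check GM)_x(\check GP)_y=(P_xM_y-P_yM_x)\det\check G$.
Combining it with the previous display gives
\begin{align}
T_xT_y\le T_x'T_y+T_xT_y'+X,\qquad X:=\eta_x\eta_yP_xM_y\det\check G.
\end{align}
We bound $X$ on three $\F$-measurable events.

\emph{Case 1: $P_x\le\frac23\alpha_x$ or $M_y\le\frac23\alpha_y$.} Suppose the first inequality holds. Then $T_x'\ge\eta_xG_{xx}(\alpha_x-P_x)\ge\frac12\eta_xG_{xx}P_x$ and $T_y\ge\eta_yG_{yy}M_y$. Hence $X\le2T_x'T_y$. If the second inequality holds, then $X\le2T_xT_y'$ in the same way.

\emph{Case 2: Case 1 fails, and $w>c_0(\alpha_x\wedge\alpha_y)$.} By symmetry, assume $\alpha_x\ge\alpha_y$. Since $\det\check G=G_{xy}/w$, we have $\E_*[X]\le\eta_x\eta_y\alpha_x\gamma/c_0$. If $\alpha_x\le1$, this is at most $C\,\E_*[T_{xy}]$. If $\alpha_x>1$, then $r_x\ge\eta_x/2$, and also $T_y'\ge\eta_yG_{xy}P_x$. So \eqref{eq:Tx} and Lemma~\ref{le:two}(iv) give $\E_*[T_xT_y']\ge\frac13\eta_x\eta_y\alpha_x\gamma\ge c\,\E_*[X]$.

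\emph{Case 3: Case 1 fails, and $w\le c_0(\alpha_x\wedge\alpha_y)$.} For all values of $\eta_x$ and $\eta_y$, we have $h_x^i\ge\frac23$, $h_y^i\le\frac13$, and $w\le c_0m$. By Lemma~\ref{le:two}(i) and (iii), the random variable in \eqref{eq:russo} is at least $c\,(\alpha_x\wedge\alpha_y\wedge1)$.

On the other hand, $\E_*[X]\le r_xr_y$ by Lemma~\ref{le:two}(i). If both pinnings have scale $\delta$, then $r_xr_y\le\delta\,(\alpha_x\wedge\alpha_y\wedge1)$. This event has probability at most $C\eps^2/\delta$. Summing over the scales, we get
\begin{align*}
\E[X1_{E_{xy}}\mid\F]\le C\ell\eps^2(\alpha_x\wedge\alpha_y\wedge1).
\end{align*}
The random variable in \eqref{eq:russo} is non-negative in every case, so the three cases together prove \eqref{eq:resp-low}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}[Proof of part (a)]
Take $\eps^2=\ell^{-4}/S(V)$. Since $|V|\le S(V)\le|V|^2$, this choice is admissible, and $\eps^2|V|\le1$. For $\lambda\in[0,1]$, let $t(\lambda)$ be the value of $\E[T_V]$ for the parameters $a+\lambda(a'-a)$.

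Lemma~\ref{le:union} shows that $t(0)<1$. We have $a'_{xy}-a_{xy}\le\ell^{-4}\eps^2$. Thus \eqref{eq:resp-up}, for the partition into singletons, and \eqref{eq:bb} give
\begin{align}
t'(\lambda)\le C\ell^{-1}(1+t(\lambda))^2.
\end{align}
For large $\ell_0$ it follows that $t(1)\le2$. Now \eqref{eq:converse} yields $S'(V)\le C\ell^2\eps^{-2}\le\ell^7S(V)$.
\end{proof}

\begin{proof}[Proof of part (b)]
Take $\eps^2=\ell^{12}/S_0$. Then $\eps^2|A_i|\le1$. The inequality $S_0\le|A_i|^2$ forces $|A_i|\ge\ell^{12}$, and shows that $\eps$ is admissible.

Let $q=\lfloor3\ell\rfloor+1$. We first work on the union of $q$ of the sets, say $A_1,\ldots,A_q$. Keep the parameters inside each set, and give the parameter $\lambda\eps^2$ to all pairs in different sets, where $\lambda\in[0,1]$. Let $f(\lambda)$ be the corresponding value of $\E[F]$. By \eqref{eq:resp-up}, $f$ is non-decreasing.

We claim that $f(1)\ge1$. Suppose instead that $f<1$ on $[0,1]$, and fix $\lambda$. Put $t_i=\E[T_{A_i}]$. By (P3) and \eqref{eq:converse}, we have $\ell^{12}\le C\ell^2(1+t_i)^2$, so
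\begin{align}\label{eq:ti}
t_i\ge c\,\ell^5.
\end{align}
Lemma~\ref{le:var} gives $\PP(T_{A_i}<t_i/2)\le8/t_i$. Hence, with probability at least $1/2$, we have $T_{A_i}\ge t_i/2$ for all $i\le q$.

Let $T_i^\delta$ be the sum of $T_x$ over those $x\in A_i$ for which $\eta_x$ has scale $\delta$. On the event just described, each $i$ has a scale with $T_i^\delta\ge t_i/(6\ell)$. Since $q$ exceeds the number of scales, two indices share such a scale. There is thus a deterministic pair $i\ne j$ for which this happens with probability at least $q^{-2}$. For this pair,
\begin{align}\label{eq:match}
\E\Big[\sum_\delta T_i^\delta T_j^\delta\Big]\ge c\,\ell^{-4}t_it_j.
\end{align}

Now sum \eqref{eq:resp-low} over $x\in A_i$ and $y\in A_j$. All the derivatives $\partial_{xy}\E[F]$ are non-negative, so
\begin{align}\label{eq:sum}
\E\Big[\sum_\delta T_i^\delta T_j^\delta\Big]\le C\ell f'(\lambda)+C\,\E\big[F(1+T_{A_i}+T_{A_j})\big].
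\end{align}
By Lemma~\ref{le:var}, $\E[F^2]\le3$ and $\E[T_{A_i}^2]\le2t_i^2$. By the Cauchy--Schwarz inequality and \eqref{eq:ti}, the last term in \eqref{eq:sum} is at most $C(t_i+t_j)\le C\ell^{-5}t_it_j$. Comparing with \eqref{eq:match}, we find
\begin{align*}
f'(\lambda)\ge c\,\ell^{-5}t_it_j\ge c\,\ell^5>1.
\end{align*}
This holds for every $\lambda\in[0,1]$, which is a contradiction. The claim follows.

By Lemma~\ref{le:union} and (P3), the sum of $\tau_V(x,y)$ over pairs in different sets among $A_1,\ldots,A_q$ is at least $c\ell^{-3}\eps^{-2}=c\ell^{-15}S_0$. Averaging over all choices of $q$ sets out of $n$ gives
\begin{align*}
S(V)\ge\frac{n(n-1)}{q(q-1)}\,c\,\ell^{-15}S_0\ge\ell^{-18}n^2S_0.
\end{align*}
\end{proof}

\section{Bounds in the hierarchical and Euclidean models}\label{sec:lattice}

We abbreviate $S_k=S(\Lambda_k)$, and let $\bar\tau_k=S_k/|\Lambda_k|^2$ be the average two-point function in a block. By (P3), $S_{k+K}\ge2^{dK}S_k$, so $\chi_k$ is non-decreasing in $k$. As a function of $a>0$, $S_k$ is non-decreasing. It is also continuous, because the laws of the weights are continuous in total variation.

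\subsection{Renormalization}

\begin{lemma}[Two finite-size criteria]\label{le:runaway}
There are $D_0$ and $k_0$, depending only on $d$ and $\sigma$, such that the following hold.
\begin{enumerate}
\item[(a)] On either lattice, suppose that $(a\wedge1)2^{-\sigma k}\chi_k>k^{D_0}$ for some $k\ge k_0$. Then there is $C$ with $\bar\tau_N\ge e^{-C(\log N)^2}$ for all $N\ge2$.
\item[(b)] On the hierarchical lattice, suppose that $a2^{-\sigma k}\chi_k<k^{-D_0}$ for some $k\ge k_0$. Then there is $C$ with $\chi_N\le e^{C(\log N)^2}$ for all $N\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $D_0$ large, and then $k_0$ large. In both parts we apply Theorem~\ref{thm:general} to $\Lambda_{k+K}$, with $K\le k$ and $\ell=4dk$.

(a) Set $\phi_k=(a\wedge1)2^{-(d+\sigma)k}S_k$, so that $k^{D_0}<\phi_k\le2^{dk}$. Let $K=\lfloor(\log_2\phi_k)/(4d)\rfloor$. We have $S_k\ge\phi_k|\Lambda_k|\ge\ell^{12}|\Lambda_k|$. All parameters in $\Lambda_{k+K}$ are at least
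\begin{align*}
2^{-(d+\sigma)K}\phi_k/S_k\ge\sqrt{\phi_k}/S_k\ge\ell^{12}/S_k.
\end{align*}
Theorem~\ref{thm:general}(b), applied to the partition into $k$-blocks, gives
\begin{align}\label{eq:step}
\bar\tau_{k+K'}\ge\ell^{-18}\bar\tau_k\qquad\text{for }0\le K'\le K.
\end{align}
When $2^{dK'}<4\ell$, this follows instead from $S_{k+K'}\ge2^{dK'}S_k$. In particular,
\begin{align}
\phi_{k+K}\ge\ell^{-18}2^{(d-\sigma)K}\phi_k\ge2^{(d-\sigma)K/2}\phi_k>(2k)^{D_0}.
\end{align}
The hypothesis therefore holds again at level $k+K$. The next step length is at least $K+(d-\sigma)K/(8d)-1\ge(1+c)K$. Hence level $N$ is reached after $O(\log N)$ steps. By \eqref{eq:step}, each step costs a factor of at most $(4dN)^{18}$.

(b) Now set $\phi_k=a2^{-(1+\sigma)k}S_k<k^{-D_0}$ and $K=k\wedge\lfloor\frac12\log_2(1/\phi_k)\rfloor$. Start from $\Lambda_{k+K}$ with all parameters between different $k$-blocks set to zero. This model has $S=2^KS_k$. The parameters to be restored are at most
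\begin{align*}
\frac{\phi_k}{S_k}\le\frac{\sqrt{\phi_k}}{2^KS_k}\le\frac{\ell^{-8}}{2^KS_k}.
\end{align*}
Theorem~\ref{thm:general}(a) gives $\chi_{k+K}\le\ell^7\chi_k$. Consequently,
\begin{align}
\phi_{k+K}\le\ell^72^{-\sigma K}\phi_k\le2^{-\sigma K/2}\phi_k<(2k)^{-D_0}.
\end{align}
The hypothesis holds again at level $k+K$, and the next step length is at least $\min\{2K,K+\sigma K/4-1\}\ge(1+c)K$. We conclude as in (a), using the monotonicity of $\chi_N$ between steps.
\end{proof}

\subsection{Recurrence and transience}

The sets $V_k=\Lambda_k-\Lambda_k$ exhaust the lattice. On the hierarchical lattice, $V_k=\Lambda_k$. Identify all vertices outside $V_k$ to one vertex $\rho$, adding the weights of parallel edges. Let $\theta_k$ be the two-point function between $0$ and $\rho$ in this wired graph. By (P3), $\theta_k$ is non-decreasing in $a$. The following criterion is standard on locally finite graphs, see \cite{SZ,P}.

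\begin{lemma}[Recurrence criterion]\label{le:criterion}
The reinforced walk is recurrent if and only if $\theta_k\to0$. This is the case for all sufficiently small $a$.
\end{lemma}

\begin{proof}
Until it leaves $V_k$, the walk agrees with the reinforced walk on the wired graph. Let $u$ be pinned at $0$. The probability of reaching $\rho$ before returning to $0$ is $\E[g_{0\rho}e^{u_\rho}/Y]$, where $Y=\sum_yW_{0y}e^{u_y}$. The ratio inside the expectation is at most $1$. Recurrence means that this probability tends to $0$.

Rescaling $\eta$ in the normalization of \eqref{eq:nu} shows that the law of $\langle\eta,\psi\rangle$ depends only on $\sum_x\eta_x$. We apply this with $0$ as the added vertex in (P2). It follows that the law of $Y\in(0,\infty)$ does not depend on $k$. So the walk is recurrent if and only if $g_{0\rho}I_{g_{0\rho}}\to0$ in probability. This is equivalent to $g_{0\rho}\to0$ in probability, and by \eqref{eq:kappa} to $\theta_k\to0$.

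For small $a$, we use the fractional moment argument of \cite{CZ}. Last exit decompositions write $\psi_0$ as a sum over self-avoiding paths $0=x_0,\ldots,x_n=\rho$. Each term is the product over $i<n$ of $W_{x_ix_{i+1}}$ and the $(x_i,x_i)$ entry of the inverse of the restriction of $H$ to $V_k\setminus\{x_0,\ldots,x_{i-1}\}$. Integrate over $\beta_{x_0},\beta_{x_1},\ldots$ in this order. By (P1), each of these entries is conditionally dominated by $Z^{-2}$. Since $\E[W_e^{1/4}]\le Ca_e$, we get
\begin{align*}
\E[\psi_0^{1/4}]\le\sum_{\text{paths}}\ \prod_{i<n}Ca_{x_ix_{i+1}}.
\end{align*}
If $C\sum_ya_{0y}<1$, the right side is the tail of a convergent sum over lattice paths, and tends to $0$. As $\E[\psi_0]=1$, it follows that $\theta_k=\E[\sqrt{\psi_0}]\to0$.
\end{proof}

\begin{lemma}[Small susceptibility implies recurrence]\label{le:rec}
On the hierarchical lattice, if $2^{-\sigma k}\chi_k\to0$, then the walk is recurrent.
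\end{lemma}

\begin{proof}
In the wired graph, the weights $W_{z\rho}$ are independent of the weights inside $\Lambda_k$. They are Gamma distributed with shape at most $Ca2^{-\sigma k}$, so $\E[\sqrt{W_{z\rho}}]\le Ca2^{-\sigma k}$. By \eqref{eq:free} and (P2),
\begin{align*}
\sqrt{\psi_0}\le|Z|^{-1}\sum_{z\in\Lambda_k}e^{u_z/2}\sqrt{W_{z\rho}},
\end{align*}
where $u$ is the field on $\Lambda_k$ pinned at $0$. Since $\Lambda_k$ is a group, $\sum_z\tau_{\Lambda_k}(0,z)=\chi_k$. The sum therefore has mean at most $Ca2^{-\sigma k}\chi_k$. Hence $\psi_0\to0$ in probability, and $\theta_k\to0$.
\end{proof}

\begin{lemma}[Large susceptibility implies transience]\label{le:trans}
On either lattice, if $\bar\tau_k\ge e^{-C(\log k)^2}$ for all $k\ge2$, then the walk is transient.
\end{lemma}

\begin{proof}
\emph{A tree of blocks.} Choose $\zeta\in(0,\frac12)$ with $(d+\sigma)(1+\zeta)^2<2d$. Let $k_1$ be large, and set
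\begin{align*}
k_{j+1}=\lceil(1+\zeta)k_j\rceil,\qquad p_j=2^{-\sqrt{k_j}},\qquad q_j=\lceil p_j^{-4}\rceil.
\end{align*}
Generation $j\ge1$ consists of $q_1\cdots q_{j-1}$ distinct $k_j$-blocks in $\Lambda_{k_{j+1}}\setminus\Lambda_{k_j}$. There is room for them, because their number is $2^{O(\sqrt{k_j})}$. Give each block of generation $j$ its own $q_j$ children in generation $j+1$.

Lower all parameters between a block of generation $j$ and one of its children to the common value $a2^{-(d+\sigma)k_{j+2}}$. By the choice of $\zeta$, their sum is at least $1$. With probability at least $c$, some edge between the two blocks thus has weight at least $1$. In that case, choose one such edge uniformly and lower its weight to $1$. We call its endpoints the exit point in the parent and the entry point of the child. They are independent and uniform. If there is no such edge, choose the two points independently and uniformly anyway.

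Connect $0$ to the block of generation $1$ in the same way, which succeeds with positive probability. Keep the weights inside the chosen blocks, and delete all other edges.

Fix $n\ge2$. Keep the generations below $n$, and only the entry points of generation $n$, which we call leaves. The leaves lie outside $V_{k_n}$, and all other remaining vertices lie inside. Identifying the leaves to $\rho$ gives a graph whose weights are dominated by those of the wired graph. Let $g^{(n)}$ be its effective weight between $0$ and $\rho$. By (P3),
\begin{align}\label{eq:dominate}
\theta_{k_n}\ge\E[\kappa(g^{(n)})].
\end{align}

Now keep the leaves distinct and pin the field at $0$. Let $\mathcal C_n$ be the effective conductance from $0$ to the set of leaves in the network $W_{xy}e^{u_x+u_y}$. Eliminate all vertices other than $0$ and the leaves. By (P1), the eliminated variables have the same law whether or not the leaves are identified. We obtain
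\begin{align*}
g^{(n)}=\sum_l\check W_{0l},\qquad\mathcal C_n=\sum_l\check W_{0l}e^{u_l},
\end{align*}
where $l$ runs over the leaves. Thus $g^{(n)}$ is the conditional mean of $\mathcal C_n$. If the walk were recurrent, then \eqref{eq:dominate} and \eqref{eq:kappa} would give $g^{(n)}\to0$ in probability, and hence $\mathcal C_n\to0$ in probability. We show that this fails.

\emph{Open children.} The density \eqref{eq:mu} factorizes at cut vertices. So, given the connecting edges, the increments of $u$ inside the different blocks and along the connecting edges are independent. Inside a block, they have the law of the field pinned at its entry point.

Let $B$ be a block of generation $j<n$, with entry point $x$. Let $B'$ be a child of $B$, with exit point $y\in B$ and entry point $x'\in B'$. Call $B'$ \emph{open} if the connecting edge exists, $u_x\le u_y\le u_{x'}$, and the effective weight $g_{xy}$ inside $B$ is at least $p_j$.

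Since $\kappa(g)\le1\wedge Cg^{1/3}$, we have $\PP(g_{xy}\ge c\bar\tau_{k_j}^3)\ge\bar\tau_{k_j}/2$. For large $k_1$, the hypothesis gives $c\bar\tau_{k_j}^3\ge p_j$. By \eqref{eq:kappa}, each child is therefore open with probability at least $c\bar\tau_{k_j}^{5/2}\ge p_j$. It follows that, with probability at least $p_j/2$, the block $B$ has at least $q_jp_j/2$ open children.

\emph{Backward induction.} Let $\mathcal C(B)$ be the conductance from the entry point of $B$ to the leaves below it, computed with the field pinned at that entry point. For a leaf it is $\infty$. We claim that
\begin{align}\label{eq:induction}
\PP(\mathcal C(B)\ge p_j/2)\ge p_j/4\qquad\text{for $B$ in generation }j\le n.
\end{align}
For an open child $B'$, there is a unit flow from $x$ to $x'$ with energy at most $1/p_j+1$. Take the convex combination of these flows with coefficients proportional to $\mathcal C(B')$, and continue it to the leaves. This gives
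\begin{align*}
\frac1{\mathcal C(B)}\le\frac1{p_j}+1+\Big(\sum_{B'\text{ open}}\mathcal C(B')\Big)^{-1}.
\end{align*}
The variables $\mathcal C(B')$ are independent of one another and of the set of open children. Suppose that \eqref{eq:induction} holds in generation $j+1$, and that $B$ has at least $q_jp_j/2$ open children. Since $k_{j+1}\le2k_j$, the number $q_jp_jp_{j+1}^2$ is large. So the sum in the last display is at least $1$ with conditional probability at least $1/2$. This proves \eqref{eq:induction}.

Taking $j=1$, we find $c>0$ with $\PP(\mathcal C_n\ge c)\ge c$ for all $n$. Hence the walk is transient.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:hier} and \ref{thm:Zd}]
Let $\mathcal O$ be the set of $a>0$ that satisfy the hypothesis of Lemma~\ref{le:runaway}(a). It is open and closed upwards. For fixed $k$, comparison with a single edge shows that $\chi_k\to2^{dk}$ as $a\to\infty$. Since $\sigma<d$, the set $\mathcal O$ is non-empty.

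By Lemmas~\ref{le:runaway} and \ref{le:trans}, the walk is transient for $a\in\mathcal O$. By Lemma~\ref{le:criterion}, it is recurrent for small $a$. Hence $\mathcal O=(a_+,\infty)$ with $0<a_c\le a_+<\infty$. Since $a_+\notin\mathcal O$,
\begin{align*}
\chi_k(a)\le\chi_k(a_+)\le(a_+\wedge1)^{-1}k^{D_0}2^{\sigma k}\qquad(a\le a_+,\ k\ge k_0).
\end{align*}
A larger exponent $D$ absorbs the constant and the levels $2\le k<k_0$. This proves Theorem~\ref{thm:Zd}, the upper bound in \eqref{eq:main}, and part 3 of Theorem~\ref{thm:hier}.

On the hierarchical lattice, let $\mathcal L$ be the set of $a>0$ that satisfy the hypothesis of Lemma~\ref{le:runaway}(b). It is open and closed downwards. It is non-empty because $\chi_{k_0}\le2^{k_0}$. By Lemmas~\ref{le:runaway} and \ref{le:rec}, the walk is recurrent for $a\in\mathcal L$. Thus $\mathcal L=(0,a_-)$ with $0<a_-\le a_c$, and part 2 follows. Finally, $a_-\notin\mathcal L$ gives
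\begin{align*}
\chi_k(a)\ge\chi_k(a_-)\ge a_-^{-1}k^{-D_0}2^{\sigma k}\qquad(a\ge a_-,\ k\ge k_0),
\end{align*}
which yields the lower bound in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Let $x\ne y$, pin the field at $x$, and write $g=g_{xy}$. Given $W$ and $u$, the variance of $s_y$ is the effective resistance $1/(ge^{u_y})$. Thus
\begin{align*}
2g(B_{xy}-1)=2g(\cosh u_y-1)+Z^2,
\end{align*}
where $Z$ is independent of $(W,u)$. Given $g$, the density of $\log I_g$ shows that the first summand also has the law of $Z^2$. So $B_{xy}-1$ is conditionally exponential with rate $g$, and $\E[B_{xy}^{-1/2}\mid g]$ is comparable to $\sqrt g\wedge1$. By \eqref{eq:kappa},
\begin{align*}
c\,\E[B_{xy}^{-1/2}]\le\tau_{\Lambda_k}(x,y)\le Ck\big(\E[B_{xy}^{-1/2}]+4^{-k}\big).
\end{align*}
We average over $x$ and $y$ and apply \eqref{eq:main}.
\end{proof}

\end{document}
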